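# Motion by powers of curvature without a sign condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interior Hölder estimates for the curvature are proved for graphs moving by any positive power of the mean curvature, which may vanish or change sign. It follows that Lipschitz viscosity solutions are classical, and that classical solutions start from every Lipschitz entire graph and every smooth closed two-sided hypersurface. The mean curvature may be replaced by a uniformly monotone concave or convex function of the principal curvatures, and for surfaces by any uniformly monotone function.

## 1. Introduction

The local regularity theory of mean curvature flow places no restriction on the sign of the curvature. Ecker and Huisken [EH1–2] showed that a gradient bound is enough to control the second fundamental form $A$:

**Theorem 1.** *If a smooth mean curvature flow is a graph with gradient at most $L$ over a ball $B_R\subset\mathbb R^n$ for a time $R^2$, then $|A|\le C(n,L)/R$ over $B_{R/2}$ at the final time. Every Lipschitz entire graph has a smooth evolution for all $t>0$, with $|A|\le Ct^{-1/2}$.*

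Much less is known when the speed is a power $|H|^{k-1}H$ with $k\ne1$. The linearised equation contains the factor $|H|^{k-1}$, so it is degenerate or singular wherever $H=0$. The classical theory therefore assumes $H>0$, as in the following result of Schulze [S]:

**Theorem 2.** *Let $k>0$. A smooth closed hypersurface in $\mathbb R^{n+1}$ with $H>0$ has a unique smooth evolution with speed $H^k$ on a finite maximal time interval. If it is strictly convex, it contracts to a point.*

Noncompact graphs were treated by Franzen [F] under convexity and by Maurer [M] under mean convexity. Hölder estimates in the presence of this degeneracy were obtained for convex hypersurfaces by Cabezas-Rivas and Sinestrari [CS] and by Andrews and McCoy [AM]. Nonconvex curves with $k=1/3$ were studied in [AST]. For general hypersurfaces there are viscosity solutions [CGG], [IS], but to my knowledge it has been open whether they are ever classical, even for a short time and from smooth data.

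In this paper I remove the sign condition. Fix $k>0$, and let $f$ be a symmetric Lipschitz function of the principal curvatures $\kappa$ such that
$$
f(0)=0,\qquad 0<\lambda\le\frac{\partial f}{\partial\kappa_i}\le\Lambda,\qquad\text{and either } n\le2 \text{ or } f \text{ is concave or convex.}
$$
Examples are $H$, and $H+c|A|$ with $|c|<1$. The normal velocity is $|f|^{k-1}f$, with signs chosen so that a graph with upward normal satisfies
$$
u_t=\sqrt{1+|Du|^2}\;|f(\kappa)|^{k-1}f(\kappa).\tag{1}
$$
Write $Q_r=B_r\times(-r^2,0]$. A function is $C^{2,1}$, or classical, if $u$, $Du$, $D^2u$ and $u_t$ are continuous.

**Theorem 3.** *Let $u$ be a continuous viscosity solution of (1) in $Q_1$ with $|Du|\le L$. Then $u$ is classical, and*
$$
\|D^2u\|_{C^\alpha(Q_{1/2})}+\|u_t\|_{C^\alpha(Q_{1/2})}\le C,
$$
*where $\alpha>0$ and $C$ depend only on $n,k,\lambda,\Lambda$ and $L$.*

**Theorem 4.** *Let $u_0:\mathbb R^n\to\mathbb R$ have Lipschitz constant $L$. Then (1) has a solution $u\in C(\mathbb R^n\times[0,\infty))$ with initial data $u_0$ which is classical for $t>0$ and satisfies*
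$$
|Du|\le L,\qquad |D^2u|\le Ct^{-1/(k+1)}.
$$
*It is the only viscosity solution with these data which grows at most linearly in $x$ on each finite time interval.*

A family of closed immersed hypersurfaces is called a classical solution if it has the prescribed velocity and, locally in time, is the normal graph of a $C^{2,1}$ function over a smooth hypersurface.

**Theorem 5.** *Let $X_0:M^n\to\mathbb R^{n+1}$ be a smooth closed immersed hypersurface with a unit normal field. There is a classical solution on a finite interval $(0,T)$ which converges to $X_0$ in $C^1$ as $t\to0$, has locally Hölder continuous curvature, and satisfies $\limsup_{t\to T}\max|A|=\infty$. If $k\ge1$, any two classical solutions converging to $X_0$ in $C^1$ agree while both exist.*

I do not claim uniqueness in Theorem 5 for $k<1$.

Smoothness cannot be expected. For $f=H$ and $k>1$, the function $u=g(x_1+t)$ solves (1) if $g'\ge0$ and
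$$
g''=(1+g'^2)^{\frac32-\frac1{2k}}(g')^{1/k}.
$$
This has a solution near $0$ which vanishes for $\xi\le0$ and has $g''(\xi)\sim c\,\xi^{1/(k-1)}$ as $\xi\downarrow0$. In particular $\alpha\le1/(k-1)$.

The speed satisfies an equation of porous medium type, in general not in divergence form. Hölder estimates for nonnegative solutions of such equations are due to Chang-Lara and Santos [CLS]. Here the speed changes sign, and the proof uses the equation for $u$ as well as that for $u_t$.

Several ingredients come from earlier work. Cylinders adapted to the size of the solution are DiBenedetto's [D]. The alternative in Section 3.3 is modelled on the gradient estimates of Imbert, Jin and Silvestre [IJS]. One branch of it is a small perturbation argument in the manner of Savin [Sa] and Y. Wang [WY], which here rests on an estimate of Andrews [A]. For the $p$-Laplace evolution, where the degeneracy lies in the gradient, the time derivative was recently shown to be bounded [LLYZ] and Hölder continuous [P].

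## 2. Background results

### 2.1 Structure conditions

Call a function $G$ of symmetric matrices *admissible* if $G(0)=0$,
$$
\lambda\operatorname{tr}N\le G(M+N)-G(M)\le\Lambda\operatorname{tr}N\qquad(N\ge0),
$$
and either $n\le2$ or $G$ is concave or convex. This class is compact under locally uniform convergence. It is preserved on replacing $G$ by $a^{-1}(G(M_0+a\,\cdot)-G(M_0))$ with $a\neq0$.

Fix $0<k_0\le1\le k_1$. Let $\Phi$ be the class of odd continuous functions $\varphi$, positive on $(0,\infty)$, with
$$
a^{k_0}\varphi(s)\le\varphi(as)\le a^{k_1}\varphi(s)\qquad(a\ge1,\ s>0).
$$
Then $\varphi'(s)$ is comparable to $\varphi(s)/s$ almost everywhere. Call $\varphi$ *normalised* if $\varphi(1)=1$. The normalised functions form a compact class and are uniformly Hölder continuous on bounded sets.

The estimates will be proved for equations
$$
u_t=b(Du)\,\varphi\big(F(D^2u,Du)\big),\qquad |Du|\le L.\tag{2}
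$$
Here $\varphi\in\Phi$, and for $|p|,|p'|\le L$ the function $F(\cdot,p)$ is admissible and
$$
|F(M,p)-F(M,p')|\le\Lambda|M||p-p'|,\qquad \Lambda^{-1}\le b\le\Lambda,\qquad |b(p)-b(p')|\le\Lambda|p-p'|.
$$
Matrices carry the Euclidean norm. Equation (1) has this form, with new constants $\lambda,\Lambda$ depending on $L$, because the $\kappa_i$ are the eigenvalues of
$$
(1+|p|^2)^{-1/2}(I+p\otimes p)^{-1/2}M(I+p\otimes p)^{-1/2}.
$$

A constant is *universal* if it depends only on $n,\lambda,\Lambda,L,k_0,k_1$. The Pucci operators $\mathcal M^\pm$ have universal ellipticity constants, which may change from one use to the next.

If $u$ solves (2), then $-u$ solves an equation of the same form. So does
$$
R^{-1}u(Rx,T_Rt),\qquad T_R=R/\varphi(1/R),\tag{3}
$$
with $RF(M/R,p)$ in place of $F$ and the normalised function $\varphi(s/R)/\varphi(1/R)$ in place of $\varphi$.

### 2.2 The Krylov–Safonov estimates

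The following are standard forms of the results of [KS]; see [W] for viscosity solutions.

**Theorem 6.** *Let $z$ be continuous on $Q_1$, with inequalities understood in the viscosity sense.*

*(a) If $\mathcal M^-(D^2z)-K\le z_t\le\mathcal M^+(D^2z)+K$, then $\|z\|_{C^\alpha(Q_r)}\le C_r(\sup|z|+K)$ for $r<1$, with $\alpha>0$ universal.*

*(b) For each $\delta\in(0,1)$ there are $\varrho,\theta\in(0,\frac12)$ with the following property. If $z\ge0$, $z_t\ge\mathcal M^-(D^2z)-|Dz|$ and $|\{z\ge\delta\}|\ge\delta|Q_1|$, then $z\ge\theta$ in $Q_\varrho$.*

Part (b) includes the strong maximum principle: if such a supersolution vanishes at the origin, it vanishes identically.

### 2.3 Elliptic estimates

The next result combines Caffarelli's perturbation theorem [C] with the estimates of Evans and Krylov (see [CC]), or with those of Nirenberg [N] when $n=2$.

**Theorem 7.** *There is a universal $\alpha_0>0$ such that, for $0<\alpha\le\alpha_0$ and admissible $G$, viscosity solutions of $G(D^2z)=g$ in $B_1$ satisfy*
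$$
\|z\|_{C^{2,\alpha}(B_{1/2})}\le C_\alpha\big(\sup|z|+\|g\|_{C^\alpha(B_1)}\big).
$$

For bounded right-hand sides this has the following consequence. Throughout, a *quadratic* is a polynomial in the space variables of degree at most two.

**Lemma 8.** *There are universal $C_1$ and $\alpha_1>0$ with the following property. Suppose $G$ is admissible, $z\in C^2(\overline{B_1})$, $|G(D^2z)|\le2$ and $|z|\le\Gamma$. Then for each $\rho\in(0,1]$ there is a quadratic $q$ with $G(D^2q)=0$ and*
$$
|z-q|\le C_1(\Gamma\rho^{\alpha_1}+1)\rho^2\quad\text{in }B_\rho.
$$

*Proof.* Let $\tilde z$ solve $G(D^2\tilde z)=0$ with the boundary values of $z$. The maximum principle gives $|\tilde z|\le\Gamma$ and $|z-\tilde z|\le C$. Let $q$ be the second order Taylor polynomial of $\tilde z$ at $0$. By Theorem 7, $|z-q|\le C(\Gamma\mu^{2+\alpha_0}+1)$ in $B_\mu$ for $\mu\le\frac12$.

Fix $\mu$ with $C\mu^{\alpha_0}\le\frac12$. Then $\mu^{-2}(z-q)(\mu\,\cdot)$ satisfies the hypotheses with the operator $G(D^2q+\cdot)$, and with $\Gamma/2+C\mu^{-2}$ in place of $\Gamma$. Iteration gives the result. ∎

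### 2.4 Uniformly parabolic equations

The following is a version for viscosity solutions of Theorems 5 and 6 of Andrews [A], and the proof is his argument.

**Theorem 9.** *Let $G$ be admissible. Let $\psi$ be increasing, with $\psi(0)=0$ and with universal Lipschitz bounds for $\psi$ and $\psi^{-1}$. Let $z$ be a viscosity solution of $z_t=\psi(G(D^2z))$ in $Q_1$ with $|z|\le1$. Then there is a quadratic $q$ such that, with $c=\psi(G(D^2q))$,*
$$
|c|\le C_2,\qquad |z-q-ct|\le C_2r^{2+\gamma_1}\ \text{ in }Q_r\quad(r\le\tfrac12),
$$
*for universal $C_2$ and $\gamma_1\in(0,1)$.*

*Proof.* The equation is uniformly parabolic and translation invariant. Repeated application of Theorem 6(a) to difference quotients in time, as in [CC, §5.3] and [W], gives a universal Hölder estimate for $z_t$ in $Q_{3/4}$.

Each time slice is therefore a viscosity solution of $G(D^2z)=\psi^{-1}(z_t)$, with Hölder continuous right-hand side. Theorem 7 applies to it, and by continuity to the slice $t=0$. Take $q$ to be the Taylor polynomial of $z(\cdot,0)$ at $0$, so that $c=z_t(0,0)$, and integrate $z_t$ in time. ∎

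## 3. Hölder continuity of second derivatives

The main step is the following a priori estimate.

**Theorem 10.** *Let $u\in C^{2,1}(Q_1)$ solve (2) with $\varphi$ normalised. Then*
$$
\|D^2u\|_{C^\alpha(Q_{1/2})}+\|u_t\|_{C^\alpha(Q_{1/2})}\le C,
$$
*with $\alpha>0$ and $C$ universal.*

In this section I prove it under the additional assumption
$$
|D^2u|\le2\quad\text{in }Q_1,\tag{4}
$$
which is removed in Section 4. By (4) there is a universal $\omega_0\ge1$ with $|u_t|\le\Lambda^{-1}\varphi(\omega_0)$.

### 3.1 The equation for the time derivative

Let $0<\omega\le\omega_0$, and consider the set where
$$
(4\Lambda)^{-1}\varphi(\omega)<|u_t|<2\Lambda\varphi(\omega).
$$
I claim that on this set $w=u_t$ satisfies, in the viscosity sense,
$$
\mathcal M^-(D^2w)-C|Dw|\le\frac{\omega}{\varphi(\omega)}\,w_t\le\mathcal M^+(D^2w)+C|Dw|.\tag{5}
$$

Put $z=h^{-1}(u(x,t)-u(x,t-h))$, and subtract the equations at times $t$ and $t-h$. On a compact subset, and for small $h$, the two values of $F$ have the same sign and size comparable to $\omega$. The corresponding difference quotient of $\varphi$ is therefore comparable to $\varphi(\omega)/\omega$.

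By (4), the difference of the two values of $F$ is $h(a^{ij}z_{ij}+O(|Dz|))$, with $a^{ij}$ uniformly elliptic. The change in $b$ contributes $O(\varphi(\omega)|Dz|)$ to $z_t$. Hence $z$ satisfies (5) classically. Since $z\to w$ locally uniformly as $h\to0$, the claim follows.

### 3.2 Regularity where the speed is nearly constant

**Lemma 11.** *There is a universal $\gamma\in(0,1)$, and for each $\Gamma\ge1$ there are $\delta\in(0,\frac12)$ and $C$, with the following property. Let $G$ be admissible, let $\psi\in\Phi$ be normalised, and let $v(y,s)\in C^{2,1}(Q_1)$ satisfy*
$$
v_s=\psi(G(D^2v)+g),\qquad |v|\le\Gamma+1,\qquad |v_s|\le1,\qquad |g|\le\delta(|y|+|s|^{1/2}).\tag{6}
$$
*Suppose that one of the sets $\{v_s\ge1-\delta\}$ and $\{v_s\le-1+\delta\}$ has measure at least $(1-\delta)|Q_1|$. Then for each $r\le1$ there is a quadratic $q$ with $|v(\cdot,0)-q|\le Cr^{2+\gamma}$ in $B_r$.*

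*Proof.* By symmetry, assume the first set is the large one.

Although $\psi$ may degenerate at zero, its chords from a point away from zero do not. For $c\in[\frac12,\frac32]$ and $\tau\in[-1,1]$ with $\tau\ne c$, the ratio $(\tau-c)/(\psi^{-1}(\tau)-\psi^{-1}(c))$ lies between universal positive constants. Thus
$$
v_s-c=a(y,s)\big(G(D^2v)-\psi^{-1}(c)+g\big),\qquad C^{-1}\le a\le C,\tag{7}
$$
throughout $Q_1$, including the points where $v_s=0$. Call $P=q(y)+cs$ a *model* if $q$ is a quadratic and $c=\psi(G(D^2q))$.

*Step 1: Improvement of the approximation.* Put $\gamma=\gamma_1/2$, and fix $\mu\le\frac12$ with $C_2\mu^{\gamma_1}\le\frac12\mu^\gamma$. I claim there is a universal $\varepsilon_0>0$ with the following property. Suppose that $v_s=\psi(G(D^2v)+g)$ and $|v_s|\le1$ in $Q_1$, and that for some $\varepsilon\le\varepsilon_0$ and some model $P$ with $c\in[\frac12,\frac32]$,
$$
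|v-P|\le\varepsilon,\qquad |g|\le\varepsilon_0\varepsilon.
$$
Then there is a model $P'=q'+c's$ with
$$
|v-P'|\le\varepsilon\mu^{2+\gamma}\ \text{ in }Q_\mu,\qquad |c'-c|\le(C_2+1)\varepsilon.\tag{8}
$$

If not, take a sequence of counterexamples with $\varepsilon\to0$ and $g/\varepsilon\to0$ uniformly. The functions $z=(v-P)/\varepsilon$ satisfy $z_s=\psi^*(G^*(D^2z)+g/\varepsilon)$, where
$$
\psi^*(\tau)=\frac{\psi(\psi^{-1}(c)+\varepsilon\tau)-c}{\varepsilon},\qquad
G^*(N)=\frac{G(D^2q+\varepsilon N)-G(D^2q)}{\varepsilon}.
$$
By (7) and Theorem 6(a) they are locally equicontinuous. The operators $G^*$ are admissible, and the functions $\psi^*$ are uniformly bi-Lipschitz on intervals which exhaust $\mathbb R$.

A subsequence therefore converges to a solution of an equation covered by Theorem 9. Let $q_\infty+c_\infty s$ be the polynomial given by that theorem, and take $q'=q+\varepsilon q_\infty$. The corresponding model has
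$$
c'=c+\varepsilon\psi^*(G^*(D^2q_\infty))=c+\varepsilon(c_\infty+o(1)).
$$
It satisfies (8) far enough along the sequence, which is a contradiction.

*Step 2: The first approximation.* Fix $\varepsilon_1\le\varepsilon_0$ with $(C_2+1)\varepsilon_1/(1-\mu^\gamma)\le\frac14$. I claim there is $r_1=r_1(\Gamma)\le\frac12$ such that, if $\delta$ is small, some model with $|c-1|\le\frac14$ satisfies $|v-P|\le\varepsilon_1r_1^2$ in $Q_{r_1}$.

Consider any sequence of solutions with $\delta\to0$. It is locally equicontinuous by (7) with $c=1$, and $v_s\to1$ in $L^1$. A subsequence thus converges to $z(y)+s$, where $G_\infty(D^2z)=1$ in the viscosity sense for a limit $G_\infty$ of the operators.

By Theorem 7, $|z-q|\le C(\Gamma)|y|^{2+\alpha_0}$ in $B_{1/2}$ for a quadratic $q$ with $G_\infty(D^2q)=1$. Choose $r_1$ with $C(\Gamma)r_1^{\alpha_0}\le\varepsilon_1/2$. The models built on $q$ have $c\to1$ along the subsequence, and the claim follows by contradiction.

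*Step 3: Iteration.* Decrease $\delta$ so that $2\delta\le\varepsilon_0\varepsilon_1$. Apply Step 1 successively to $r^{-2}v(ry,r^2s)$, with $r=r_1\mu^j$ and $\varepsilon=\varepsilon_1\mu^{j\gamma}$. The condition on $g$ holds because $|g|\le2\delta r$ in $Q_r$. The choice of $\varepsilon_1$ keeps $c$ in $[\frac12,\frac32]$. Restricting the resulting models to $s=0$ proves the lemma. ∎

### 3.3 Spatial regularity of second derivatives

Fix a point of $Q_{3/4}$ and move it to the origin. Put $p_0=Du(0,0)$, $b_0=b(p_0)$ and $G_0=F(\cdot,p_0)$, and define
$$
Q(r,\omega)=B_r\times(-\tau,0],\qquad \tau=\frac{r^2\omega}{b_0\varphi(\omega)}.
$$
Let $\Gamma=\max\{1,4C_1\}$, and take $\delta$ from Lemma 11. Let $\eta>0$ be a small universal constant, to be fixed below.

Call a pair $(r,\omega)$ *good* if $\omega\le\omega_0$, $r\le\eta\omega$, the closure of $Q(r,\omega)$ lies in the domain of $u$, and

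1. $|u_t|\le b_0\varphi(\omega)$ in $Q(r,\omega)$;
2. $|u(\cdot,0)-q|\le\Gamma\omega r^2$ in $B_r$ for some quadratic $q$ with $G_0(D^2q)=0$.

The pair $(r_0,\omega_0)$ is good for a small universal $r_0$, with $q$ the tangent plane of $u(\cdot,0)$.

Given a good pair, define
$$
v(y,s)=\frac{u(ry,\tau s)-q(ry)}{\omega r^2},\qquad
G(N)=\frac{G_0(D^2q+\omega N)}{\omega},\qquad
\psi(\xi)=\frac{\varphi(\omega\xi)}{\varphi(\omega)}.
$$
Then $|v_s|\le1$ and $|v|\le\Gamma+1$ in $Q_1$.

To check the rest of (6), note that (4) and the structure conditions give
$$
u_t=b_0\,\varphi\big(G_0(D^2u)+e\big),\qquad |e|\le C|Du-p_0|.
$$
The variation of $b$ has been moved inside $\varphi$, using the fact that $\varphi^{-1}(a\xi)/\varphi^{-1}(\xi)$ lies between $a^{1/k_0}$ and $a^{1/k_1}$.

The function $u(\cdot,\tau s)-u(\cdot,0)$ is bounded on $B_r$ by $\omega r^2|s|$, and its Hessian is bounded by $4$. Interpolation on the ball of radius $r|s|^{1/2}$ bounds its gradient at $0$ by $Cr|s|^{1/2}$. Hence
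$$
|Du(ry,\tau s)-p_0|\le Cr(|y|+|s|^{1/2}).
$$
So (6) holds with $g=e/\omega$, provided $\eta$ is small. Decreasing $\eta$ again, (5) shows that $w=v_s$ satisfies
$$
\mathcal M^-(D^2w)-|Dw|\le w_s\le\mathcal M^+(D^2w)+|Dw|\qquad\text{where }|w|>\tfrac14.
$$

There are now two cases.

*Case 1: The measure hypothesis of Lemma 11 holds.* Then for every $r'\le r$ there is a quadratic $q'$ with
$$
|u(\cdot,0)-q'|\le C\omega\,(r'/r)^\gamma r'^2\quad\text{in }B_{r'}.\tag{9}
$$

*Case 2: It fails.* Then the two functions $\min\{1\pm w,\frac12\}$ are nonnegative supersolutions in all of $Q_1$. Each is at least $\delta$ on a set of measure at least $\delta|Q_1|$. Theorem 6(b) gives $|w|\le1-\theta$ in $Q_\varrho$.

Choose $\sigma\in[\frac12,1)$ with $\sigma^{k_1}\ge1-\theta$. Then choose $\rho\le\varrho$ with
$$
2^{k_1}\rho^2\le\varrho^2,\qquad \Gamma\rho^{\alpha_1}\le1.
$$
I claim that $(\rho r,\sigma\omega)$ is good.

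Since $\varphi(\sigma\omega)\ge\sigma^{k_1}\varphi(\omega)$, the cylinder $Q(\rho r,\sigma\omega)$ corresponds to a subset of $Q_\varrho$, and condition 1 holds there. Next, $|G(D^2v)|\le2$ by (6). Lemma 8 therefore gives a quadratic $\tilde q$ with $G(D^2\tilde q)=0$ and
$$
|v(\cdot,0)-\tilde q|\le2C_1\rho^2\le\Gamma\sigma\rho^2\quad\text{in }B_\rho.
$$
This is condition 2, for the quadratic $q(x)+\omega r^2\tilde q(x/r)$. Finally $\rho r\le\eta\sigma\omega$ because $\rho\le\sigma$. This proves the claim.

Start from $(r_0,\omega_0)$ and repeat until Case 1 occurs, if it ever does. Put $\alpha=\min\{\gamma,\log\sigma/\log\rho\}$. The good pairs $(r_j,\omega_j)=(\rho^jr_0,\sigma^j\omega_0)$ satisfy $\omega_j\le Cr_j^\alpha$.

By condition 2 and (9), for every $r\le r_0$ the function $u(\cdot,0)$ is within $Cr^{2+\alpha}$ of a quadratic on $B_r$. The centre was arbitrary, so Campanato's characterisation of Hölder spaces gives, in the original coordinates,
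$$
\|D^2u(\cdot,t)\|_{C^\alpha(B_{3/4})}\le C\qquad(-\tfrac9{16}<t\le0).\tag{10}
$$

### 3.4 Regularity in time

We have $|u(\cdot,t)-u(\cdot,t')|\le C|t-t'|$. Interpolation with (10) gives
$$
|Du(x,t)-Du(x,t')|+|D^2u(x,t)-D^2u(x,t')|\le C|t-t'|^{\alpha/(2+\alpha)}
$$
in $Q_{1/2}$. Since $\varphi$ is Hölder continuous, (2) then gives a Hölder estimate for $u_t$. After decreasing $\alpha$, this proves Theorem 10 under assumption (4).

## 4. A bound for second derivatives

It remains to bound $|D^2u|$ universally in $Q_{3/4}$. Theorem 10 then follows from Section 3 and the scaling (3).

### 4.1 Rescaling

Suppose there is no such bound. Then for each $j$ there is a solution with $|D^2u|\ge100j$ at some point of $Q_{3/4}$.

There is then a point $(x_j,t_j)$, with $m=|D^2u(x_j,t_j)|\ge100j$, such that $|D^2u|\le2m$ on the cylinder
$$
B_{j/m}(x_j)\times\Big(t_j-\frac{j}{m\varphi(m)},\,t_j\Big]\subset Q_1.
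$$
To find it, move repeatedly to a point of the current cylinder where $|D^2u|$ is more than twice as large. Since $\varphi(m)\ge1$, the total displacement is at most $1/50$ in both space and time. The process stops because $D^2u$ is bounded on compact sets.

Rescale about $(x_j,t_j)$ by (3) with $R=1/m$, and subtract a constant. By Section 3, a subsequence converges locally, together with its derivatives $Du$, $D^2u$ and $u_t$. The limit $U$ is a classical solution of an equation of the form (2) on $\mathbb R^n\times(-\infty,0]$, with
$$
|DU|\le L,\qquad |D^2U|\le2,\qquad |D^2U(0,0)|=1.\tag{11}
$$

### 4.2 The limit is stationary

Suppose $S=\sup U_t>0$. By Section 3, suitable translates of $U$ converge to a solution $V$ with $V_t\le S$ and $V_t(0,0)=S$.

Near any point where $V_t=S$, the inequalities (5) hold with $\varphi(\omega)=S$. By the strong maximum principle, the set $\{x:V_t(x,0)=S\}$ is open as well as closed, so it is all of $\mathbb R^n$. Hence $F(D^2V,DV)$ has a positive lower bound at time $0$.

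On the other hand, $V(\cdot,0)$ is Lipschitz, so $V(x,0)-\varepsilon|x|^2$ attains a maximum for each $\varepsilon>0$. At that point $F(D^2V,DV)\le2n\Lambda\varepsilon$, which is a contradiction for small $\varepsilon$.

The same argument applies to $-U$. Therefore $U_t=0$ and $F(D^2U,DU)=0$.

### 4.3 The limit is linear

I use the Ladyzhenskaya–Ural'tseva method for gradient estimates [LU], with a sup-convolution in place of differentiation, since $F$ is only Lipschitz.

Fix $\xi\in\mathbb R^n$ and put $V=U-\xi\cdot x$. For $0<h<\frac14$ let
$$
V^h(x)=\max_y\Big(V(y)-\frac{|x-y|^2}{2h}\Big),\qquad z=\frac2h\,(V^h-V).
$$
By (11) the maximum is attained at a unique point $y$, and $V^h$ is $C^2$. With $N=D^2U(y)$,
$$
D^2V^h(x)=N(I-hN)^{-1}\ge N+\tfrac h2N^2,\qquad \tfrac h2Dz(x)=DU(y)-DU(x).
$$
Put $p=DU(x)$. The equation at $x$, and then at $y$, gives
$$
\tfrac h2\mathcal M^+(D^2z)\ge F(D^2V^h(x),p)\ge F(N,p)+\tfrac h2\lambda|N|^2\ge\tfrac h2\big(\lambda|N|^2-\Lambda|N||Dz|\big).
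$$
Thus $\mathcal M^+(D^2z)\ge-C|Dz|^2$, and so $\mathcal M^+(D^2e^{Kz})\ge0$ for a universal $K$.

As $h\to0$, $z\to|DU-\xi|^2$ uniformly. Hence $\zeta=\exp(K|DU-\xi|^2)$ is a bounded viscosity subsolution on $\mathbb R^n$.

The supersolution $\sup\zeta-\zeta$ has infimum zero. Apply Theorem 6(b) to its rescalings, regarded as functions independent of time. This shows that, for each $\varepsilon>0$, the proportion of $B_R$ on which it exceeds $\varepsilon$ tends to zero as $R\to\infty$. In other words, $|DU-\xi|^2$ converges in density to its supremum.

Taking $\xi=0,e_1,\dots,e_n$ shows that $DU$ converges in density to a constant vector $p_*$. Taking $\xi=p_*$ then gives $\sup|DU-p_*|=0$. This contradicts (11), and Theorem 10 is proved. ∎

## 5. Existence and regularity of solutions

### 5.1 Approximating flows and barriers

Let $f_j$ be a radial mollification of $f$ at scale $1/j$, with a constant subtracted so that $f_j(0)=0$. It satisfies the same hypotheses as $f$. Put
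$$
\varphi_j(s)=(j^{-2}+s^2)^{(k-1)/2}s.
$$
These functions belong to $\Phi$ with $k_0=\min\{1,k\}$ and $k_1=\max\{1,k\}$.

Call the flow with speed $\varphi_j(f_j)$ the *$j$-flow*. It is smooth and strictly parabolic, so it has short-time solutions for smooth periodic graphs and smooth closed hypersurfaces. By Theorem 10 and the Schauder estimates, these continue for as long as they are locally graphs of bounded gradient over balls of fixed size.

By (3), Theorem 10 gives estimates independent of $j$. In particular, a solution with $|Du|\le L$ on $B_R(x)\times(t-T_R,t]$ satisfies
$$
|D^2u(x,t)|\le C/R.\tag{12}
$$

Let $\varphi$ be $\varphi_j$ or $|s|^{k-1}s$. For $L'>L$ and $C$ large, the function
$$
u(y,t_0)+L'\sqrt{R^2+|x-y|^2}+C\varphi(1/R)(t-t_0)
$$
is a strict supersolution. If $|Du|\le L$, a first contact with $u$ can occur only within distance $C(L,L')R$ of $y$. Together with the corresponding subsolution, this gives
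$$
|u(y,t)-u(y,t_0)|\le C\big(R+\varphi(1/R)(t-t_0)\big)\qquad(t>t_0)\tag{13}
$$
for viscosity solutions defined on a ball of that radius.

The same barriers apply to an entire solution of linear growth which is Lipschitz only at time $t_0$, if $L'$ also exceeds the growth rate. For (1), the choice $R=(t-t_0)^{1/(k+1)}$ makes the right side of (13) equal to $C(t-t_0)^{1/(k+1)}$.

### 5.2 Entire graphs

*Proof of Theorem 4.* Choose smooth periodic functions with Lipschitz constant at most $L$ which converge locally uniformly to $u_0$; the periods may tend to infinity. Evolve the $j$th by the $j$-flow. Comparison with translates preserves the Lipschitz bound, so these solutions exist for all time.

By Theorem 10 and (13), a subsequence converges to a solution $u$ of (1) which is classical for $t>0$ and attains the initial data. Since $T_R\to R^{k+1}$ as $j\to\infty$, (12) gives the stated bound for $D^2u$.

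Let $v$ be another viscosity solution of linear growth with the same data. By (13), $|v-u|\le Ct^{1/(k+1)}$ on any finite time interval. Fix $t_0>0$ and $\varepsilon>0$. For $t\ge t_0$ the derivatives $Du$ and $D^2u$ are bounded, so
$$
u+Ct_0^{1/(k+1)}+\varepsilon(t-t_0)+\eta\sqrt{1+|x|^2}
$$
is a strict classical supersolution for all sufficiently small $\eta>0$. It lies above $v$ at time $t_0$ and for large $|x|$, and hence for all $t\geq t_0$ in the interval. Letting $\eta$, $\varepsilon$ and $t_0$ tend to zero in turn gives $v\le u$. The reverse inequality is proved in the same way. ∎

Uniqueness has a further consequence, used below. If smooth periodic data are uniformly Lipschitz and converge uniformly, then their $j$-flows converge to the solution in Theorem 4, uniformly on finite time intervals.

### 5.3 Viscosity solutions

*Proof of Theorem 3.* The solution will be approximated locally by periodic ones.

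Assume $u(0,0)=0$. By (13), $u$ is universally bounded and Hölder continuous in time on $B_{7/8}\times[-\frac12,0]$. Multiply $u$ by a cutoff which equals $1$ on $B_{3/4}$ and is supported in $B_{7/8}$, and extend the result with period $2$ in each space variable. Call this function $\bar u$, and let $L_1$ be a universal bound for $|D\bar u|$. Let $d$ be the periodic extension of $(\frac12-|x|)_+$.

Divide $[-\frac12,0]$ into steps of length $h$, and define $U$ as follows. Start from $\bar u(\cdot,-\frac12)$. During each step evolve by Theorem 4. At the end of each step, replace $U$ by the median of $\bar u-d$, $U$ and $\bar u+d$. Both operations preserve the bound $|DU|\le L_1+1$.

At the start of each step, $U=u$ on $\partial B_{3/4}$. By (13), $|U-u|\le Ch^{1/(k+1)}$ there throughout the step. The comparison principle applies within each step because $U$ is classical, and the replacement does not increase $|U-\bar u|$. Induction on the steps gives
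$$
|U-u|\le Ch^{1/(k+1)}\quad\text{in }B_{3/4}\times[-\tfrac12,0].\tag{14}
$$
For small $h$, the replacements therefore leave $U$ unchanged on $B_{2/5}$.

To apply Theorem 10 across the ends of the steps, fix such an $h$ and construct smooth approximations $U_j$. Let $\chi$ be a periodic cutoff which equals $1$ on $B_{1/3}$ and is supported in the translates of $B_{2/5}$. Start $U_j$ from a mollification of the initial data of $U$, and evolve by the $j$-flow during each step. At the end of a step, restart from $\chi U_j+(1-\chi)\tilde U_j$, where $\tilde U_j$ is a mollification at scale $1/j$ of the new data for $U$.

By induction over the finitely many steps, $U_j\to U$ uniformly and $|DU_j|\le L_1+2$ for large $j$. Each $U_j$ is smooth on each closed step, and is unchanged on $B_{1/3}$ at each restart. The equation then shows that $\partial_tU_j$ is also continuous across the restarts there. So $U_j$ is a $C^{2,1}$ solution of the $j$-flow in $B_{1/3}\times(-\frac12,0]$.

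Theorem 10 gives estimates in a fixed cylinder about the origin, independent of $j$ and $h$. Let $j\to\infty$ and then $h\to0$. By (14), $u$ is $C^{2,1}$ in that cylinder and satisfies the same estimates. Translation and scaling complete the proof. ∎

### 5.4 Closed hypersurfaces

*Proof of Theorem 5.* I first show that if a smooth closed hypersurface has $|A|\le K$, then its $j$-flows exist for a time $T_0(K)>0$ independent of $j$.

Write the solution as a normal graph $X_0+v\nu_0$. There are $r,\delta>0$, depending on $n$ and $K$, such that the following holds while $|v|+|\nabla v|\le\delta$. Near each $z\in M$, the solution is the graph of a function $u$ over the ball $B_r$ in the initial tangent plane at $z$, with $|Du|\le1$. Moreover
$$
v(z,t)=u(0,t),\qquad |\nabla v(z,t)|\le2|Du(0,t)|,
$$
and the initial function $u_0$ satisfies $u_0(0)=0$, $Du_0(0)=0$ and $|D^2u_0|\le C(K)$.

For $y\in B_{r/2}$, use the barriers
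$$
u_0(y)+Du_0(y)\cdot(x-y)\pm\big(K'|x-y|^2+C't\big).
$$
For large $K'$, the gradient bound forces any first contact to be interior. For large $C'$ there can be no such contact. Hence $|u-u_0|\le C't$ on $B_{r/2}$.

Since $T_R\le2R^{1+k_0}$ for $R\le1$, (12) gives $|D^2u|\le Ct^{-1/(1+k_0)}$ on $B_{r/4}$ for small $t$. Interpolation between these two bounds yields
$$
|v|+|\nabla v|\le Ct^{k_0/(2+2k_0)}.\tag{15}
$$
So the condition $|v|+|\nabla v|\le\delta$ persists for a time $T_0(K)$, which may be taken nonincreasing in $K$.

By Theorem 10, a subsequence of the $j$-flows of $X_0$ converges on $(0,t_1]$, where $t_1=T_0(\max|A|)$. The limit is a classical solution with locally Hölder continuous curvature, and it attains $X_0$ in $C^1$ by (15).

Suppose a subsequence converges up to time $t_m$, and let $K_m$ be one more than the maximum of $|A|$ for the limit at that time. The convergence is in $C^2$, so for large $j$ the $j$-flows continue to $t_{m+1}=t_m+T_0(K_m)$. They are smooth across $t_m$ and are uniformly Lipschitz local graphs on both sides of it. Theorem 10 therefore gives a further subsequence converging up to $t_{m+1}$. A diagonal sequence produces a classical solution on $(0,T)$, where $T=\lim t_m$.

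At a point where $|X|$ attains its maximum $R(t)$, the inward speed is at least $(n\lambda/R)^k$, whichever way the normal points. Hence $T<\infty$. It follows that $T_0(K_m)\to0$, and so $K_m\to\infty$.

Finally let $k\ge1$, and write two solutions as normal graphs $v_1,v_2$ over $X_0$ for small $t$. Theorem 10 applies to each, and gives $|\nabla^2v_i|\le Ct^{-1/(k+1)}$.

At a positive spatial maximum of $v_1-v_2$, the gradients agree and the Hessians are ordered. The function $f(\kappa)$ depends on the height $v$ with Lipschitz constant at most $C(1+|\nabla^2v|)$, and $|s|^{k-1}s$ has derivative $k|s|^{k-1}$. So at such a point
$$
\partial_t(v_1-v_2)\le Ct^{-k/(k+1)}(v_1-v_2).
$$
The coefficient is integrable at $t=0$, so Gronwall's inequality gives $v_1\le v_2$, and by symmetry $v_1=v_2$. At any later time up to which the solutions agree, the same argument applies over a nearby smooth hypersurface, with bounded coefficient. They therefore agree while both exist. ∎
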